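\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Av}{\operatorname{Av}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Ballistic escape of solitons]{Ballistic escape of solitons from Anderson localization for the quintic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The focusing quintic Schr\"odinger equation on the line is studied in a fixed, smooth random potential in which every solution of the linear equation is localized. It is shown that, almost surely and at every strength of the disorder, the nonlinear equation has global solutions of finite variance whose entire mass travels to infinity at a positive speed. There is such a solution for each classical energy above the supremum of the potential. It is a soliton whose center moves like a classical particle for all times and whose width is of order $1/t$. The same solutions exist in every nonconstant, stationary and ergodic potential with bounded derivatives.
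\end{abstract}

\section{Introduction}

\subsection{Overview of earlier results and heuristic discussion}

A one-dimensional random Schr\"odinger operator typically has pure point spectrum \cite{GMP,DSS}. Every solution of the linear equation is then localized, in the sense that
\begin{equation}\label{eq:Tight}
\lim_{R\to\infty}\ \sup_{t\ge0}\int_{|x|>R}|\psi(x,t)|^2\,dx=0.
\end{equation}
Whether this survives a nonlinearity is a question that goes back to Fr\"ohlich, Spencer and Wayne \cite{FSW}; see the review \cite{FKS}. Wang and Zhang \cite{WZ} take the lattice version of \eqref{eq:Tight} as the criterion for nonlinear localization, and point out that its validity for general data is open.

The rigorous results known to us concern mostly lattices, and they support localization. They provide localized almost periodic and quasi-periodic solutions \cite{FSW,BW}, and localization over long but finite times \cite{WZ,CSZ}. Simulations show slow, subdiffusive spreading \cite{PS,FlKS}. The usual argument against indefinite spreading is that a packet which spreads becomes small, and hence linear \cite{FKS}.

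A soliton could avoid this argument, since it moves without spreading. Abou Salem and Sulem \cite{AS}, building on \cite{FGJS}, proved that a stable soliton in a random potential $\lambda V(hx)$, $h\ll1$, behaves like a classical particle up to times of order $|\log h|/\lambda h$. In a fixed potential, however, a soliton of fixed size radiates, and it is predicted to lose its mass or its speed \cite{KGSV,Ga}. To our knowledge, no solution that carries a positive amount of mass to infinity through a completely localizing medium has been constructed, for any power nonlinearity.

We construct such solutions, and so show that \eqref{eq:Tight} can fail in the strongest way: {\it all} of the mass escapes, at a {\it positive speed}. We use the particle picture of \cite{AS}, but we let the solution generate the small parameters. For the quintic equation, solitons of all widths $h$ have the same mass. In units of its own size, a soliton of width $h$ sees a fixed potential $V$ as $h^2V(h\,\cdot)$, which is both weak and slowly varying. If $h(t)\to0$ fast enough, the particle picture may therefore hold forever.

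It remains to see why the width should decay. To leading order, the center $a$ and the width $h$ obey
\[
\ddot a=-2V'(a),\qquad \ddot h=-2V''(a)h.
\]
The second equation is the linearization of the first. For an orbit that passes above the potential, it has the solution $\dot a$ and a linearly growing solution, and neither decays. The outcome is decided by the next term, a force of order $h^3$ with a random coefficient. An exact identity, \eqref{eq:Sign} below, shows that its effective mean is {\it always repulsive}. The averaged equation has the form $\ddot z=kz^3$ with $k>0$, and it has a solution proportional to $1/t$.

\subsection{Description of the problem}

We consider the equation
\begin{equation}\label{eq:NLS}
i\partial_t\psi=(-\partial_x^2+V)\psi-f(\psi),\qquad f(\psi)=|\psi|^4\psi,\qquad x\in\bbR.
\end{equation}
Our main example is the Anderson potential
\begin{equation}\label{eq:Anderson}
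V(x;\omega)=\sum_{n\in\mathbb Z}q_n(\omega)U(x-n).
\end{equation}
Here $U\in C_0^\infty((-\frac12,\frac12))$ is real and not identically zero, and the $q_n$ are bounded, nonconstant, independent and identically distributed real random variables. No smallness is assumed. By \cite[Theorem 1.1]{DSS}, the operator $-\partial_x^2+V$ almost surely has pure point spectrum with exponentially decaying eigenfunctions. In particular, \eqref{eq:Tight} holds for every $L^2$ solution of the linear equation.

The soliton profile is
\[
\eta(y)=3^{1/4}(\cosh 2y)^{-1/2},\qquad \eta''-\eta+\eta^5=0,\qquad M:=\int\eta^2=\frac{\sqrt3\,\pi}{2}.
\]
For $\sigma=(a,v,\gamma,h,b)\in\bbR^5$ with $h>0$, we define the unitary operator
\[
(\cT_\sigma u)(x)=h^{-1/2}\exp\Big(i\gamma+\frac{iv}{2}(x-a)+\frac{ib}{4h}(x-a)^2\Big)\,u\Big(\frac{x-a}{h}\Big).
\]
For $E>\sup V$, the speed of a classical particle of energy $E$ at the point $x$ is
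\[
c(x)=2\sqrt{E-V(x)}.
\]
We write $\Av(g)=\lim_{X\to+\infty}X^{-1}\int_0^Xg$, and set
\begin{equation}\label{eq:Constants}
\bar c=\frac1{\Av(c^{-1})},\qquad \kappa=\Big(\Av(c^{-3})\,\Av\big(c^3(c'')^2\big)\Big)^{1/2}.
\end{equation}

\begin{theorem}\label{th:Main1}
Let $V$ be given by \eqref{eq:Anderson}. Almost surely, the following holds for every $E>\sup V$. The constants \eqref{eq:Constants} exist and are positive. There are a solution $\psi\in C([0,\infty);H^1(\bbR))$ of \eqref{eq:NLS} with $\int|\psi|^2=M$, a $C^1$ path $\sigma(t)$ and a constant $C$ such that, for all $t\ge0$,
\begin{gather*}
\|\psi-\cT_{\sigma}\eta\|_{L^2}\le \frac{C}{(1+t)^{4}},\qquad
\|\partial_x(\psi-\cT_{\sigma}\eta)\|_{L^2}\le \frac{C}{(1+t)^{3/2}},\\
\int(x-a(t))^2|\psi(x,t)|^2\,dx\le \frac{C}{1+t}.
\end{gather*}
As $t\to\infty$, the parameters satisfy $b=O(t^{-1})$ and
\[
|\dot a-c(a)|+|v-c(a)|=O(t^{-2}),\qquad \frac{a}{t}\to\bar c,\qquad h=\Big(\frac{4}{\pi\kappa}+o(1)\Big)\frac{c(a)}{a}.
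\]
In particular $x\psi(\cdot,0)\in L^2$ and, for every $\delta>0$,
\[
\int_{|x-\bar ct|>\delta t}|\psi|^2\,dx\to0,\qquad \frac1{t^2}\int x^2|\psi|^2\,dx\to M\bar c^{\,2}.
\]
\end{theorem}

A deterministic version, Theorem \ref{th:Main2}, is stated in Section \ref{sec:General}.

\begin{remark}
The theorem shows that nonlinear localization cannot hold for all data. It does not address typical data, small data, or the cubic lattice equation simulated in \cite{PS,FlKS}. Our solutions have exactly the mass $M$, and $\|\partial_x\psi\|_{L^2}$ is of order $t$.
\end{remark}

\begin{remark}
No solution of finite variance and mass at most $M$ has a second moment that grows faster than $t^2$. This follows from an argument of Banica \cite{Ba}. The functional $H_0(u)=\frac12\int|u'|^2-\frac16\int|u|^6$ is nonnegative when $\int|u|^2\le M$ \cite{We1}. Applying this to $e^{i\theta x^2}\psi$ for all real $\theta$ gives $|\Im\int x\bar\psi\psi_x|^2\le2H_0(\psi)\int x^2|\psi|^2$. Since $H_0(\psi)$ is bounded by conservation of energy, $\|x\psi\|_{L^2}$ grows at most linearly.
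\end{remark}

The proof follows the scheme of \cite{AS}: a skew-orthogonal decomposition, an approximate Lyapunov functional for the fluctuation, and an analysis of the resulting classical motion. The functional of \cite{AS} is the energy in the frame of the soliton. It is not suitable here, because $\dot h/h$ oscillates and does not tend to zero, which would cost a constant factor in each unit of time. We use instead the number of Bogoliubov quasi-particles, written as an operator geometric mean \cite{KA}. This quadratic form equals the $L^2$ norm up to a localized term, so that it is insensitive to the potential far from the soliton.

Several other tools are borrowed. The construction backward from a final time, followed by compactness, is due to Merle \cite{Me}, and the shooting argument is of the type used in \cite{CMM}. The quadratic phase is the lens transform, see \cite{Car}. The corrected profile and the orthogonality conditions are modelled on Rapha\"el and Szeftel \cite{RS}. Solutions of mass $M$ that blow up in finite time in a potential are constructed in \cite{BCD,Ma}. Concentration in infinite time, at a logarithmic rate and without a potential, is obtained in \cite{MR} on $\bbR^2$ and in \cite{Ch} on the torus. Solitons escaping from a decaying potential are constructed in \cite{NR}.

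The paper is arranged as follows. Section \ref{sec:General} treats general potentials, and Section \ref{sec:Prelim} collects the properties of the soliton that we need. Section \ref{sec:LongTime} controls the fluctuation on arbitrarily long time intervals. Section \ref{sec:Limit} analyzes the width and proves the theorems. The Lyapunov functional is constructed in the Appendix.

\subsection{Notation}
\begin{itemize}
\item $\|\cdot\|$ is the norm of $L^2(\bbR)$, $\|\cdot\|_\infty$ is that of $L^\infty(\bbR)$, and $\langle u,\tilde u\rangle=\Re\int u\overline{\tilde u}$.
\item We write $u=u_1+iu_2$ with $u_1,u_2$ real, and $\Lambda=\frac12+y\partial_y$. A dot denotes $\partial_t$.
\item $A\lesssim B$ and $A=O(B)$ mean $|A|\le CB$. The constant $C$ never depends on the final time or the final data of the solutions considered below.
\end{itemize}

\section{General potentials}\label{sec:General}

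\subsection{The model}

Randomness enters only through the following two assumptions.
\begin{itemize}
\item[(B1)] {\it Regularity.} $V$ is real and smooth, and $V$ and each of its derivatives are bounded.
\item[(B2)] {\it Averages.} $E>\sup V$, the averages of $c^{-1}$, $c^{-3}$ and $c^3(c'')^2$ exist, and the last one is positive.
\end{itemize}

\begin{remark}
Let $V$ be stationary and ergodic under $\bbR$ or $\mathbb Z$, with deterministic bounds in (B1), and let $E>\sup V$. The averages exist almost surely by Birkhoff's theorem. If the last one vanishes, then $c''\equiv0$ almost surely, so that the bounded function $c$ is constant. Hence (B2) holds unless $V$ is constant. It also holds for all nonconstant smooth periodic and quasi-periodic potentials.
\end{remark}

\subsection{Statement of the main theorem for general potentials}

\begin{theorem}\label{th:Main2}
Suppose that $V$ and $E$ satisfy (B1) and (B2). Then \eqref{eq:NLS} has a solution with all the properties listed in Theorem \ref{th:Main1}.
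\end{theorem}

\section{Mathematical preliminary}\label{sec:Prelim}

\subsection{Hamiltonian structure}

Under (B1), equation \eqref{eq:NLS} is locally well-posed in $H^1$, with uniqueness in $L^\infty_{\rm loc}H^1$ and continuous dependence on the data. A solution continues as long as its $H^1$ norm stays bounded. The mass $\|\psi\|^2$ and the energy
\[
H(\psi)=H_0(\psi)+\frac12\int V|\psi|^2,\qquad H_0(\psi)=\frac12\int|\psi_x|^2-\frac16\int|\psi|^6,
\]
are conserved; see \cite{Caz}. Schwartz data give Schwartz solutions, by the usual induction on derivatives and weights. We recall that $H_0(\eta)=0$.

\subsection{Zero modes}

The linearization at $\eta$ is $\cL u=L_+u_1+iL_-u_2$, where
\[
L_+=-\partial_y^2+1-5\eta^4,\qquad L_-=-\partial_y^2+1-\eta^4.
\]
By \cite{We2}, $\ker L_+=\bbR\eta'$, $\ker L_-=\bbR\eta$, $L_-\ge0$, and $\langle L_+u,u\rangle\ge0$ for $u\perp\eta$. If $g$ is a real Schwartz function orthogonal to $\eta'$, then $L_+u=g$ has a Schwartz solution. Let $\zeta$ be the even solution of $L_+\zeta=y^2\eta$. Direct computation gives
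\begin{equation}\label{eq:Modes}
L_+\Lambda\eta=-2\eta,\qquad L_-(y\eta)=-2\eta',\qquad L_-(y^2\eta)=-4\Lambda\eta.
\end{equation}
With $\alpha=\pi/4$, we also have
\begin{equation}\label{eq:Moments}
\int y^2\eta^2=\alpha^2M,\qquad \int y^4\eta^2=5\alpha^4M,\qquad \langle y^k\eta,\Lambda\eta\rangle=-\frac k2\int y^k\eta^2.
\end{equation}
It follows that $\langle\eta,\zeta\rangle=-\frac12\langle\Lambda\eta,y^2\eta\rangle=\frac12\alpha^2M\ne0$.

\subsection{Soliton manifold}

Define the polynomials
\[
\ell_3=\frac{y^3}6-\frac{\alpha^2y}2,\qquad \ell_4=\frac{y^4}{24}-\frac{5\alpha^2y^2}{12}.
\]
By \eqref{eq:Moments}, $\langle\ell_3\eta,\eta'\rangle=0$ and $\langle\ell_4\eta,\Lambda\eta\rangle=0$. Hence there are an odd Schwartz function $\chi_3$ and an even one $\chi_4$ with $L_+\chi_j=-\ell_j\eta$. Both are orthogonal to $\eta$, the first by parity and the second by \eqref{eq:Modes}. Our soliton manifold consists of the functions
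\[
\Psi_\sigma=\cT_\sigma P,\qquad P=\eta+h^5V'''(a)\chi_3+h^6V''''(a)\chi_4.
\]
The profile $P$ is real, and $\|P\|^2=M+O(h^{10})$ for $h\le1$.

\subsection{Skew-orthogonal decomposition}

We decompose solutions as
\begin{equation}\label{eq:SOD}
\psi=\Psi_\sigma+w,\qquad w=\cT_\sigma\ve,\qquad \langle\ve,\varphi_j\rangle=0\quad(1\le j\le5),
\end{equation}
where
\[
(\varphi_1,\dots,\varphi_5)=(y^2\eta,\ y\eta,\ i\zeta,\ i\eta',\ i\Lambda\eta).
\]
Thus $\ve$ is skew-orthogonal to five of the six modes $\eta',\Lambda\eta,\zeta,i\eta,iy\eta,iy^2\eta$. The remaining product $\langle\ve,\eta\rangle$ will be controlled by conservation of mass. The matrix
\begin{equation}\label{eq:Matrix}
\big(\langle X_k,\varphi_j\rangle\big)_{j,k},\qquad (X_1,\dots,X_5)=(\Lambda\eta,\ \eta',\ -i\eta,\ -iy\eta,\ -iy^2\eta),
\end{equation}
is upper triangular with nonzero diagonal, by parity and \eqref{eq:Moments}.

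\subsection{The Lyapunov functional}

Let $\Pi_\phi=\langle\cdot,\phi\rangle\phi$ and $B_0=1-\partial_y^2$. For a large constant $C_0$, the operators
\[
B_+=L_++C_0(\Pi_\eta+\Pi_{y\eta}+\Pi_{y^2\eta}),\qquad B_-=L_-+C_0\Pi_\zeta
\]
satisfy
\begin{equation}\label{eq:Coercive}
C^{-1}B_0\le B_\pm\le CB_0.
\end{equation}
This is the standard coercivity estimate; see \cite{We2,RS}. Indeed, the null vectors of the form of $L_+$ on $\eta^\perp$ are combinations of $\eta'$ and $\Lambda\eta$, and these are excluded by orthogonality to $y\eta$ and $y^2\eta$. The null vector of $L_-$ is excluded by orthogonality to $\zeta$. Since the essential spectra start at $1$, compactness gives \eqref{eq:Coercive}. We put $\cB u=B_+u_1+iB_-u_2$.

\begin{lemma}\label{lm:G}
There is a bounded, symmetric, real-linear operator $G$ on $L^2$ such that
\begin{itemize}
\item[(a)] $C^{-1}\|u\|^2\le\langle Gu,u\rangle\le C\|u\|^2$;
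\item[(b)] $\langle Gu,i\cB u\rangle=0$ for $u\in H^2$;
\item[(c)] $\|(1+|y|)^3(G-1)u\|+\|(1+|y|)^3\partial_y(G-1)u\|\le C\|u\|$.
\end{itemize}
\end{lemma}

The proof is in the Appendix. Our Lyapunov functional is $\cC(\ve)=\langle G\ve,\ve\rangle$.

\section{Long-time dynamics in a fixed potential}\label{sec:LongTime}

In this section we assume only (B1). We solve \eqref{eq:NLS} backward from a time $T$, with
\begin{equation}\label{eq:Final}
\psi(T)=\Psi_{\sigma(T)}.
\end{equation}
If $h(T)$ is small, the conditions \eqref{eq:SOD} are equivalent to an ordinary differential equation for $\sigma$, derived in Subsection \ref{sec:Rep}. Let $(t_*,T]$ be the maximal interval on which $\psi$ and $\sigma$ exist. For constants $\Gamma\ge1$ and $X_1$, we consider the regime
\begin{equation}\label{eq:Regime}
a\ge X_1,\qquad \Gamma^{-1}\le ah\le\Gamma,\qquad \Gamma^{-1}\le v\le\Gamma,\qquad |b|\le\Gamma h.
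\end{equation}

\begin{proposition}\label{pr:Main}
For each $\Gamma$ there is $X_1$ with the following property. Suppose that $t_*\le t_0<T$ and that \eqref{eq:Regime} holds on $(t_0,T]$. Then $t_0>t_*$, and on $[t_0,T]$ we have
\begin{equation}\label{eq:Bounds}
\|w\|\lesssim a^{-4},\qquad \|w_x\|\lesssim a^{-3/2},\qquad \int(x-a)^2|\psi|^2\lesssim a^{-1},
\end{equation}
and
\begin{equation}\label{eq:Effective}
\begin{aligned}
\dot a&=v+O(a^{-6}),&\quad \dot v&=-2V'(a)-\alpha^2h^2V'''(a)+O(a^{-4}),\\
\dot h&=b+O(a^{-6}),&\quad \dot b&=-2hV''(a)-\tfrac53\alpha^2h^3V''''(a)+O(a^{-4}),
\end{aligned}
\end{equation}
as well as $\dot\gamma=O(a^2)$. The constants depend only on $V$ and $\Gamma$.
\end{proposition}

We prove this by a continuity argument. In Lemmas \ref{lm:Mod}--\ref{lm:L2} we assume that $X_1$ is large and that, on an interval ending at $T$, both \eqref{eq:Regime} and
\begin{equation}\label{eq:Boot}
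\|w\|\le a^{-15/4},\qquad \|w_x\|\le1
\end{equation}
hold. We shall use that $\|\ve\|=\|w\|$ and
\begin{equation}\label{eq:Sup}
\|\ve\|_\infty^2=h\|w\|_\infty^2\le h\|w\|\,\|w_x\|.
\end{equation}

\subsection{Reparametrized equations of motion}\label{sec:Rep}

Below, $V$ and its derivatives are evaluated at $a$ unless another argument is shown. Substituting $\psi=\cT_\sigma u$ in \eqref{eq:NLS} gives
\[
h^2\partial_tu=i\big(u_{yy}-u+f(u)-Wu\big)+\cM u,
\]
where $\cM=m_1\Lambda+m_2\partial_y-i(m_3+m_4y+m_5y^2)$, with
\begin{align*}
m_1&=h(\dot h-b),\qquad m_2=h(\dot a-v),\\
m_3&=h^2\big(\dot\gamma-\tfrac12v\dot a+\tfrac14v^2+V\big)-1,\\
m_4&=\tfrac12h^3\big(\dot v+2V'+\alpha^2h^2V'''\big)-\tfrac12hb\,m_2,\\
m_5&=\tfrac14h^3\big(\dot b+2hV''+\tfrac53\alpha^2h^3V''''\big)-\tfrac14hb\,m_1,
\end{align*}
and
\[
W=h^2\big(V(a+hy)-V-hV'y-\tfrac12h^2V''y^2\big)-\tfrac12\alpha^2h^5V'''y-\tfrac5{12}\alpha^2h^6V''''y^2.
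\]
The function $W$ is real. For $h\le1$, Taylor's formula gives
\begin{equation}\label{eq:W}
|W|\lesssim h^5(1+|y|)^3,\qquad |W-h^5V'''\ell_3-h^6V''''\ell_4|\lesssim h^7|y|^5.
\end{equation}
With $u=P+\ve$, we obtain
\begin{equation}\label{eq:Eps}
h^2\partial_t\ve=-i\cL\ve+\cM(P+\ve)-iW\ve+iN(\ve)+R,
\end{equation}
where
\begin{align*}
N(\ve)&=f(P+\ve)-f(P)-\eta^4(5\ve_1+i\ve_2),\\
R&=i(P_{yy}-P+P^5-WP)-(h^2b+hm_1)\partial_hP-(h^2v+hm_2)\partial_aP.
\end{align*}
By the definition of $\chi_3$ and $\chi_4$,
\[
P_{yy}-P+P^5=(h^5V'''\ell_3+h^6V''''\ell_4)\eta+O_{L^2}(h^{10}).
\]
Moreover $\|\partial_hP\|\lesssim h^4$ and $\|\partial_aP\|\lesssim h^5$. Together with \eqref{eq:W}, \eqref{eq:Regime}, \eqref{eq:Boot} and \eqref{eq:Sup}, this gives
\begin{equation}\label{eq:RN}
\|R\|\lesssim h^7+h^5|m|,\qquad |N(\ve)|\lesssim h^5|\ve|+|\ve|^2.
\end{equation}

Since $\ve(T)=0$, the conditions \eqref{eq:SOD} hold exactly when the right side of \eqref{eq:Eps} is orthogonal to every $\varphi_j$. This is a linear system for $m=(m_1,\dots,m_5)$. Its matrix differs from \eqref{eq:Matrix} by $O(\|\ve\|+h^5)$. Where the matrix is invertible, the system takes the form
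\begin{equation}\label{eq:ODE}
\dot\sigma=F(\sigma,\psi(t)).
\end{equation}
In each pairing, all derivatives and weights can be moved onto the Schwartz function $\varphi_j$. Hence $F$ is locally Lipschitz in $\sigma$ and in $\psi\in L^2\cap L^6$. In particular, $(\psi,\sigma)$ depends continuously on $\sigma(T)$ on compact time intervals.

\begin{lemma}\label{lm:Mod}
We have $\dot a\ge(2\Gamma)^{-1}$ and
\[
|m|+|\langle\ve,\eta\rangle|+|\langle\ve,P\rangle|\lesssim a^{-7}.
\]
Consequently \eqref{eq:Effective} holds, and $\dot\gamma=O(a^2)$.
\end{lemma}

\begin{proof}
The linear system first gives $|m|\lesssim h^7+\|\ve\|$. Thus $|\dot a-v|\lesssim a^{-11/4}$, and $\dot a\ge(2\Gamma)^{-1}$. In particular $a(t)\le a(T)$. Conservation of mass now yields
\[
2\langle\ve,P\rangle=\|P(T)\|^2-\|P\|^2-\|\ve\|^2=O(a^{-15/2}),
\]
and $\langle\ve,\eta\rangle$ differs from $\langle\ve,P\rangle$ by $O(h^5\|\ve\|)$.

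By \eqref{eq:Modes}, \eqref{eq:SOD} and the definition of $\zeta$, we have $\langle-i\cL\ve,\varphi_j\rangle=0$ for $j\le4$, and $\langle-i\cL\ve,\varphi_5\rangle=2\langle\ve,\eta\rangle$. Using \eqref{eq:W} and \eqref{eq:RN} in the linear system, we find
\[
|m|\lesssim|\langle\ve,\eta\rangle|+h^7+h^5\|\ve\|+\|\ve\|^2\lesssim a^{-7}.
\]
The remaining claims follow from the definition of $m$.
\end{proof}

\subsection{Control of the fluctuation}

We estimate the gradient of $w$ with the energy, and its $L^2$ norm with $\cC$.

\begin{lemma}\label{lm:H1}
We have $\|w_x\|\lesssim a^{-3/2}$.
\end{lemma}

\begin{proof}
Let
\[
\cE(\sigma)=\tfrac14v^2+\tfrac14\alpha^2b^2+V+\tfrac12\alpha^2h^2V''.
\]
By \eqref{eq:Effective}, $\frac d{dt}\cE(\sigma)=O(a^{-4})$. Since $P$ is real and $H_0(\eta)=0$,
\begin{align*}
H(\Psi_\sigma)&=h^{-2}H_0(P)+\frac18\int(v+by)^2P^2+\frac12\int V(a+hy)P^2\\
&=\frac M2\,\cE(\sigma)+O(h^3).
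\end{align*}
Conservation of energy, \eqref{eq:Final} and $\dot a\gtrsim1$ therefore give
\[
H(\Psi_\sigma+w)-H(\Psi_\sigma)=O(a^{-3}).
\]
On the other hand, $\|\Psi_\sigma\|_\infty^4\lesssim h^{-2}$ and $\|w\|_\infty\le1$, so that
\[
H(\Psi_\sigma+w)-H(\Psi_\sigma)=\langle H'(\Psi_\sigma),w\rangle+\tfrac12\|w_x\|^2+O(h^{-2}\|w\|^2).
\]
The last term is $O(a^{-11/2})$. Since $|b|\lesssim h$,
\begin{align*}
\cT_\sigma^{-1}H'(\Psi_\sigma)&=-\frac{P_{yy}+P^5}{h^2}-\frac{iv}hP_y-\frac{ib}h\Lambda P+\Big(\frac{(v+by)^2}4+V(a+hy)\Big)P\\
&=-h^{-2}P-ivh^{-1}\eta'+O_{L^2}(1).
\end{align*}
Now $\langle\ve,i\eta'\rangle=0$ and $\langle\ve,P\rangle=O(a^{-7})$. Hence $\langle H'(\Psi_\sigma),w\rangle=O(a^{-15/4})$, and $\|w_x\|^2\lesssim a^{-3}$.
\end{proof}

\begin{lemma}\label{lm:L2}
We have $\|w\|\lesssim a^{-4}$.
\end{lemma}

\begin{proof}
By \eqref{eq:SOD}, $(\cB-\cL)\ve=C_0\langle\ve,\eta\rangle\eta$. The operator $\cM-iW$ is antisymmetric, so $\langle\ve,(\cM-iW)\ve\rangle=0$. Thus \eqref{eq:Eps} and Lemma \ref{lm:G}(b) give
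\begin{align*}
\frac{h^2}2\frac{d}{dt}\cC(\ve)={}&\big\langle G\ve,\ iC_0\langle\ve,\eta\rangle\eta+\cM P+R+iN(\ve)\big\rangle\\
&-\big\langle(\cM-iW)(G-1)\ve,\ \ve\big\rangle.
\end{align*}
By Lemma \ref{lm:G}(c) and \eqref{eq:W}, the last term is $O((|m|+h^5)\|\ve\|^2)$. With Lemma \ref{lm:Mod} and \eqref{eq:RN}, we obtain
\[
h^2\Big|\frac{d}{dt}\cC(\ve)\Big|\lesssim a^{-7}\|\ve\|+(a^{-5}+\|\ve\|_\infty)\|\ve\|^2.
\]
By \eqref{eq:Sup}, \eqref{eq:Boot} and Lemma \ref{lm:H1}, $\|\ve\|_\infty\lesssim a^{-25/8}$. We take $a$ as the independent variable and use Lemma \ref{lm:G}(a) to get
\[
\Big|\frac{d\cC}{da}\Big|\lesssim a^{-5}\cC^{1/2}+a^{-9/8}\cC.
\]
The coefficient $a^{-9/8}$ is integrable at infinity, and $\cC=0$ at time $T$. Gronwall's inequality gives $\cC^{1/2}\lesssim a^{-4}$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:Main}}

The bounds \eqref{eq:Boot} hold strictly at time $T$. For large $X_1$, Lemmas \ref{lm:H1} and \ref{lm:L2} improve them strictly. Hence they hold on all of $(t_0,T]$, together with the conclusions of the three lemmas.

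Since $\dot a\ge(2\Gamma)^{-1}$ and $a\ge X_1$, the time $t_0$ is finite. On $(t_0,T]$, the norm $\|\psi\|_{H^1}$ and the quantities $\dot\sigma$ and $1/h$ are bounded, and the matrix of the linear system is uniformly invertible. So $(\psi,\sigma)$ continues beyond $t_0$, that is, $t_0>t_*$.

It remains to estimate $I=\int(x-a)^2|\psi|^2$. We have
\[
\dot I=4\Im\int(x-a)\,\bar\psi\,\big(\psi_x-\tfrac i2\dot a\psi\big)\,dx.
\]
Insert $\psi=\Psi_\sigma+w$. The term without $w$ equals $2h\int y(v-\dot a+by)P^2=O(a^{-2})$. The mixed terms are $O(h\|w\|_{H^1}+\|w\|)=O(a^{-5/2})$. The last term is $O((I^{1/2}+h)\|w\|_{H^1})$. Therefore
\[
|dI/da|\lesssim a^{-2}+a^{-3/2}I^{1/2},\qquad I(T)\lesssim a(T)^{-2}.
\]
After integration, $S=\sup_{[t_0,T]}aI$ satisfies $S\lesssim1+S^{1/2}$. Hence $S\lesssim1$. \qed

\section{A limit theorem for the width of the soliton}\label{sec:Limit}

We now assume (B1) and (B2), and we choose the final data so that \eqref{eq:Regime} holds all the way back to a fixed position.

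\subsection{The averaged dynamics}

It is convenient to view the soliton as a pair of classical particles. Let $r=\alpha h$ and
\[
x_\pm=a\pm r,\qquad p_\pm=v\pm\alpha b,\qquad e_\pm=\tfrac14p_\pm^2+V(x_\pm)-E.
\]
Their mean energy, their energy difference and the time lag between them are
\[
e=\tfrac12(e_++e_-),\qquad d=e_+-e_-,\qquad z=\int_{x_-}^{x_+}\frac{dx}{c(x)}.
\]
Note that $p_\pm^2=c(x_\pm)^2+4e_\pm$. For fixed $a$, and with $p_\pm>0$, small values of $e$, $d$ and $z>0$ therefore determine $(v,h,b)$ uniquely and continuously.

The coefficients of the reduced system will be
\[
g_1=2c^{-3},\qquad g_2=-\tfrac16c^3V''''.
\]
Since $V=E-c^2/4$, we have $g_2=\frac1{24}c^3(c^2)''''$. Expanding $(c^3)''(c^2)''=6c^3(c'')^2+18c^2(c')^2c''+12c(c')^4$ gives the identity
\begin{equation}\label{eq:Sign}
c^3(c^2)''''=6c^3(c'')^2+\frac d{dx}\Big[c^3(c^2)'''-(c^3)'(c^2)''+6c^2(c')^3\Big].
\end{equation}
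The bracket is bounded. By (B2), both averages exist and are positive:
\[
\bar g_1:=\Av(g_1)=2\Av(c^{-3}),\qquad \bar g_2:=\Av(g_2)=\tfrac14\Av\big(c^3(c'')^2\big).
\]
Their product is $\kappa^2/2$. We introduce
\[
Y=(Z,D)=(az,a^2d),\qquad Y_*=(Z_*,-Z_*/\bar g_1),\qquad Z_*=2/\kappa,
\]
and work in the region
\begin{equation}\label{eq:Region}
a\ge X_0,\qquad p_\pm>0,\qquad |e|\le a^{-2},\qquad |Y-Y_*|\le\tfrac12Z_*.
\end{equation}
The constant $X_0$ will be fixed below.

\begin{lemma}\label{lm:Pair}
There is $\Gamma$ such that, for all large $X_0$, \eqref{eq:Region} implies \eqref{eq:Regime} and
\begin{equation}\label{eq:vr}
p_\pm=c(x_\pm)+O(a^{-2}),\quad v=c(a)+O(a^{-2}),\quad r=\tfrac12c(a)z+O(a^{-3}).
\end{equation}
Suppose that the solution with data \eqref{eq:Final} satisfies $e(T)=0$, and that \eqref{eq:Region} holds on $[t_0,T]$. Then, on this interval, $e=O(a^{-3})$ and
\begin{equation}\label{eq:ZD}
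a\frac{dZ}{da}=Z+g_1(a)D+O(a^{-1}),\qquad a\frac{dD}{da}=2D+g_2(a)Z^3+O(a^{-1}).
\end{equation}
The constants do not depend on $X_0$.
\end{lemma}

\begin{proof}
In \eqref{eq:Region}, $z$ is comparable to $1/a$, and hence so is $r$. Moreover $e_\pm=O(a^{-2})$. This gives \eqref{eq:vr} and $2\alpha b=p_+-p_-=O(a^{-1})$, and \eqref{eq:Regime} follows.

We may thus apply Proposition \ref{pr:Main}. By Taylor's formula, \eqref{eq:Effective} becomes
\[
\dot x_\pm=p_\pm+O(a^{-6}),\qquad \dot p_\pm=-2V'(x_\pm)\mp\tfrac43r^3V''''(a)+O(a^{-4}).
\]
Hence $\dot e_\pm=\mp\frac23p_\pm r^3V''''(a)+O(a^{-4})$. Taking the sum and the difference, we find
\[
\dot e=O(a^{-4}),\qquad \dot d=-\tfrac43vr^3V''''(a)+O(a^{-4}).
\]
The first equation gives $e=O(a^{-3})$. Next, $p_\pm/c(x_\pm)=1+2e_\pm/c(x_\pm)^2+O(a^{-4})$, so that
\[
\dot z=\frac{\dot x_+}{c(x_+)}-\frac{\dot x_-}{c(x_-)}=\frac{2d}{c(a)^2}+O(a^{-3}).
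\]
Dividing by $\dot a$ and using \eqref{eq:vr}, we obtain
\[
\frac{dz}{da}=g_1(a)d+O(a^{-3}),\qquad \frac{d}{da}\,d=g_2(a)z^3+O(a^{-4}).
\]
This is \eqref{eq:ZD}.
\end{proof}

We now remove the oscillations of the coefficients. The functions
\[
\theta_j(a)=\frac1a\int_0^a(g_j-\bar g_j)\,dx
\]
tend to zero as $a\to\infty$, and satisfy $a\theta_j'=g_j-\bar g_j-\theta_j$. Let
\[
\tilde Y=(\tilde Z,\tilde D)=(Z-\theta_1D,\ D-\theta_2Z^3).
\]
In these variables, \eqref{eq:ZD} reads
\[
a\frac{d\tilde Z}{da}=\tilde Z+\bar g_1\tilde D+o(1),\qquad a\frac{d\tilde D}{da}=2\tilde D+\bar g_2\tilde Z^3+o(1).
\]
The terms $o(1)$ are $O(a^{-1}+|\theta_1|+|\theta_2|)$, uniformly in the final data.

Since $\bar g_1\bar g_2Z_*^2=2$, the point $Y_*$ is an equilibrium of the limiting system. The linearization there is
\[
\begin{pmatrix}1&\bar g_1\\ 3\bar g_2Z_*^2&2\end{pmatrix},
\]
with eigenvalues $4$ and $-1$. Let $\xi=(\xi_1,\xi_2)$ be the coordinates of $\tilde Y-Y_*$ in a corresponding eigenbasis, and put $|\xi|=\max|\xi_j|$. We fix $\delta>0$ so small that $|\xi|\le\delta$ implies $|\tilde Y-Y_*|\le Z_*/4$ and
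\begin{equation}\label{eq:Saddle}
\Big|a\frac{d\xi_1}{da}-4\xi_1\Big|,\ \Big|a\frac{d\xi_2}{da}+\xi_2\Big|\ \le\ \frac14|\xi|+\varrho(a).
\end{equation}
Here $\varrho$ is a fixed continuous function that tends to zero at infinity.

Finally, we fix $X_0$ so large that Lemma \ref{lm:Pair} applies and the following hold for $a\ge X_0$.
\begin{itemize}
\item $\varrho(a)\le\delta/4$, and the bounds of Lemma \ref{lm:Pair} imply $|e|\le\frac12a^{-2}$ and $p_\pm\ge\frac12\inf c$.
\item On the disc $|Y-Y_*|\le Z_*/2$, the map $Y\mapsto\tilde Y$ is a diffeomorphism, and the box $|\xi|\le\delta$ lies in the image of the open disc. This is possible because the map tends to the identity in $C^1$.
\end{itemize}

\begin{lemma}\label{lm:Shoot}
For every $X>X_0$ there are final data \eqref{eq:Final}, with $a(T)=X$ and $e(T)=0$, and a time $t_0<T$ with $a(t_0)=X_0$, such that \eqref{eq:Region} and $|\xi|\le\delta$ hold on $[t_0,T]$.
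\end{lemma}

\begin{proof}
For $\nu\in[-\delta,\delta]$, choose $\sigma(T)$ so that $a=X$, $\gamma=0$, $e=0$ and $\xi=(0,\nu)$. This choice is continuous in $\nu$. Follow the solution backward as long as \eqref{eq:Region} and $|\xi|\le\delta$ hold. By Proposition \ref{pr:Main}, this lasts a finite time, and the solution exists slightly longer. By the choice of $X_0$, the conditions on $p_\pm$, $e$ and $Y$ hold strictly throughout.

By \eqref{eq:Saddle}, $d\xi_1^2/da>0$ when $|\xi_1|=\delta$. As $a$ decreases, the faces $\xi_1=\pm\delta$ therefore cannot be reached from the inside. Similarly, $d\xi_2^2/da<0$ when $|\xi_2|=\delta$. As $a$ decreases, a solution that reaches one of the faces $\xi_2=\pm\delta$ therefore leaves the box at once, transversally.

Suppose that no solution reaches $a=X_0$. Then $[-\delta,\delta]$ is the disjoint union of the two sets of $\nu$ for which the solution leaves through $\xi_2=\delta$ and through $\xi_2=-\delta$, at some $a>X_0$. Both sets are relatively open, by transversality and continuous dependence. The first contains $\delta$ and the second contains $-\delta$. This contradicts connectedness.
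\end{proof}

\subsection{Proof of Theorems \ref{th:Main1} and \ref{th:Main2}}

\begin{proof}[Proof of Theorem \ref{th:Main2}]
Apply Lemma \ref{lm:Shoot} with $X=X_0+n$, and translate time so that $t_0=0$. We obtain solutions $(\psi_n,\sigma_n)$ on $[0,T_n]$ with $a_n(0)=X_0$. Since $\dot a_n$ is bounded above and below, $T_n\to\infty$, and $a_n(t)$ is comparable to $1+t$ uniformly in $n$. We may take $\gamma_n(0)\in[0,2\pi)$.

By \eqref{eq:Bounds}, $\psi_n(0)$ is bounded in $H^1$ and $x\psi_n(0)$ is bounded in $L^2$. Along a subsequence, $\psi_n(0)$ therefore converges in $L^2$. On each interval $[0,t_1]$, the $\psi_n$ are bounded in $H^1$, hence in $L^\infty$, and so
\[
\frac d{dt}\|\psi_n-\psi_k\|^2\le C(t_1)\|\psi_n-\psi_k\|^2.
\]
Thus $\psi_n$ converges in $C([0,t_1];L^2\cap L^6)$ for every $t_1$. The limit $\psi$ solves \eqref{eq:NLS} and is locally bounded in $H^1$. By uniqueness, $\psi\in C([0,\infty);H^1)$. Its mass is $\lim\|P_n(T_n)\|^2=M$.

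The paths $\sigma_n$ are uniformly Lipschitz on $[0,t_1]$. Along a further subsequence they converge locally uniformly to a path $\sigma$, and by \eqref{eq:ODE} they converge locally in $C^1$. Hence \eqref{eq:Effective}, \eqref{eq:Region}, \eqref{eq:Saddle} and $|\xi|\le\delta$ hold for $\sigma$ at all times $t\ge0$. The bounds \eqref{eq:Bounds} pass to the limit by weak lower semicontinuity. Since $\|\cT_\sigma(P-\eta)\|_{H^1}\lesssim h^4$, they give the three estimates of the theorem.

By \eqref{eq:vr} and \eqref{eq:Effective}, both $v$ and $\dot a$ equal $c(a)+O(a^{-2})$. Therefore
\[
t=\int_{X_0}^{a(t)}\frac{dx}{c(x)}+O(1),
\]
and $a(t)/t\to\bar c$. The bound on $b$ is contained in \eqref{eq:Regime}.

It remains to find the width. Let $k_1=a\,d\xi_1/da-4\xi_1$ and $k_2=a\,d\xi_2/da+\xi_2$. Since $\xi_1$ is bounded,
\[
\xi_1(a)=-a^4\int_a^\infty\frac{k_1(x)}{x^5}\,dx,\qquad \xi_2(a)=\frac1a\Big(X_0\xi_2(X_0)+\int_{X_0}^ak_2(x)\,dx\Big).
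\]
With \eqref{eq:Saddle}, this gives $\limsup|\xi|\le\frac14\limsup|\xi|$. Hence $\xi\to0$ and $az\to2/\kappa$. By \eqref{eq:vr},
\[
h=\frac r\alpha=\Big(\frac4{\pi\kappa}+o(1)\Big)\frac{c(a)}a.
\]
The last two limits in Theorem \ref{th:Main1} follow from the bound on $\int(x-a)^2|\psi|^2$ and from $a/t\to\bar c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Main1}]
Every realization of \eqref{eq:Anderson} satisfies (B1), and $\sup V$ is almost surely equal to a constant. Fix $E$ above this constant. For each of the three functions in (B2), the integrals over the cells $[n-\frac12,n+\frac12]$ are bounded, independent and identically distributed. By the law of large numbers, the averages exist almost surely and equal the expectations of the cell integrals.

This holds simultaneously for all rational $E$. It then holds for all $E$, since the three functions are locally Lipschitz in $E$, uniformly in $x$ and $\omega$.

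If $q_0\ne0$, then $c$ is not constant on $[-\frac12,\frac12]$ but is constant near its endpoints, so $c''\not\equiv0$ there. Hence $\Av(c^3(c'')^2)>0$. Thus (B2) holds, and Theorem \ref{th:Main2} applies.
\end{proof}

\section{Appendix: Construction of the Lyapunov functional}

\begin{proof}[Proof of Lemma \ref{lm:G}]
On real $L^2$, define for $\tau>0$
\[
S_\tau^\pm=(B_\mp+\tau^2B_\pm^{-1})^{-1},\qquad S_\tau^0=(B_0+\tau^2B_0^{-1})^{-1}=B_0(B_0^2+\tau^2)^{-1}.
\]
We set
\[
G_\pm=\frac2\pi\int_0^\infty S_\tau^\pm\,d\tau,\qquad Gu=G_+u_1+iG_-u_2.
\]
Thus $G_\pm$ is the geometric mean of $B_\pm$ and $B_\mp^{-1}$.

(a) Inversion reverses the order of positive operators. Using this twice, we deduce from \eqref{eq:Coercive} that $C^{-1}S_\tau^0\le S_\tau^\pm\le CS_\tau^0$. By the spectral theorem, $\frac2\pi\int_0^\infty S_\tau^0\,d\tau=1$. Hence the integrals defining $G_\pm$ converge weakly, and $C^{-1}\le G_\pm\le C$.

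(b) We must show that $\langle G_+g,B_-\tilde g\rangle=\langle B_+g,G_-\tilde g\rangle$ for real $g,\tilde g\in H^2$. Let $u=S_\tau^+g$ and $\tilde u=S_\tau^-\tilde g$, so that
\[
g=B_-u+\tau^2B_+^{-1}u,\qquad \tilde g=B_+\tilde u+\tau^2B_-^{-1}\tilde u.
\]
Then
\[
\langle u,B_-\tilde g\rangle=\langle g,\tilde g\rangle-\tau^2\langle B_+^{-1}u,\tilde g\rangle,\qquad
\langle B_+g,\tilde u\rangle=\langle g,\tilde g\rangle-\tau^2\langle g,B_-^{-1}\tilde u\rangle.
\]
The products $\langle B_+^{-1}u,\tilde g\rangle$ and $\langle g,B_-^{-1}\tilde u\rangle$ both equal $\langle u,\tilde u\rangle+\tau^2\langle B_+^{-1}u,B_-^{-1}\tilde u\rangle$. Integration in $\tau$ proves the claim.

(c) We treat $G_+$; for $G_-$, exchange the signs. Write $B_\pm=B_0+K_\pm$. The operators $(1+|y|)^3K_\pm$ are bounded on $L^2$. For real $g\in L^2$, let $u=S_\tau^+g$ and $\hat u=\tau B_+^{-1}u$. Then $B_-u+\tau\hat u=g$ and $B_+\hat u=\tau u$, that is,
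\begin{equation}\label{eq:Resolvent}
u+i\hat u=(B_0-i\tau)^{-1}\big(g-K_-u-iK_+\hat u\big).
\end{equation}
We claim that $\|u\|+\|\hat u\|\lesssim(1+\tau)^{-1}\|g\|$. For large $\tau$, this follows from \eqref{eq:Resolvent} and $\|(B_0-i\tau)^{-1}\|\le1/\tau$. For bounded $\tau$, it follows from $S_\tau^+\le CS_\tau^0\le C$ and the boundedness of $B_+^{-1}$.

Taking the real part of \eqref{eq:Resolvent}, we get
\[
(S_\tau^+-S_\tau^0)g=-\Re\,(B_0-i\tau)^{-1}\big(K_-u+iK_+\hat u\big).
\]
The operator $(B_0-i\tau)^{-1}$ is the convolution with $J_\tau(y)=e^{-k|y|}/2k$, where $k=\sqrt{1-i\tau}$. Both $|k|$ and $\Re k$ are comparable to $(1+\tau)^{1/2}$, so
\[
\int(1+|y|)^3\big(|J_\tau|+|J_\tau'|\big)\,dy\lesssim(1+\tau)^{-1/2}.
\]
By Young's inequality and $1+|y|\le(1+|y-y'|)(1+|y'|)$, it follows that, for $j=0,1$,
\[
\big\|(1+|y|)^3\partial_y^j(S_\tau^+-S_\tau^0)g\big\|\lesssim(1+\tau)^{-3/2}\|g\|.
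\]
The right side is integrable in $\tau$, which proves (c).
\end{proof}

\end{document}
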